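\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\ceil}[1]{\lceil #1\rceil}

\title{The Altitude of the Complete Graph is $n/(\log n)^{\Theta(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{altitude} $f(G)$ of a graph $G$ is the minimum, over all orderings of $E(G)$, of the length of a longest path whose edges increase. The problem of finding $f(K_n)$ was posed by Chv\'atal and Koml\'os in 1971. The best bounds so far have been $n/2^{O(\sqrt{\log n\log\log n})}\le f(K_n)\le(\frac12+o(1))n$, and $f(K_n)$ has been conjectured to be linear in $n$. We improve both bounds and disprove the conjecture, showing that $\Omega(n/(\log n)^{3/2})\le f(K_n)\le O(n\log\log n/\log n)$.
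\end{abstract}

\section{Introduction}

An \emph{edge-ordered graph} is a finite simple graph together with a total order on its edges. A \emph{monotone path} of \emph{length} $j$ is a list $x_0\ldots x_j$ of distinct vertices such that $x_0x_1,\ldots,x_{j-1}x_j$ are edges and occur in increasing order. Thus our paths have a direction, and a single vertex is a monotone path of length $0$. The \emph{altitude} $f(G)$ is the greatest length of a monotone path that is guaranteed to exist however $E(G)$ is ordered. We write $\ln$ for the natural logarithm and $\e$ for its base.

The study of $f(K_n)$ began with a question of Chv\'atal and Koml\'os~\cite{CK} in 1971. Two years later, Graham and Kleitman~\cite{GK} showed that $\sqrt{n-3/4}-1/2\le f(K_n)<3n/4$. They also settled the variant in which vertices may be repeated, where a graph with average degree $d$ always has an increasing trail of length at least $d$. For paths, R\"odl~\cite{R} obtained $f(G)\ge(1-o(1))\sqrt d$. After intermediate improvements, the upper bound reached $f(K_n)\le(\frac12+o(1))n$ in a 1984 paper of Calderbank, Chung, and Sturtevant~\cite{CCS}, and to our knowledge it has not moved since.

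The exponent in the lower bound was first raised by Milans~\cite{Mi}, who introduced height tables and proved that $f(G)=\Omega(d/(n^{1/3}(\log n)^{2/3}))$ when $G$ has $n$ vertices and sufficiently large average degree $d$. In particular, $f(K_n)=\Omega((n/\log n)^{2/3})$. Buci\'c, Kwan, Pokrovskiy, Sudakov, Tran, and Wagner~\cite{BKPSTW} combined height tables with a regularization lemma to prove
\[ f(G)\ge \frac{d}{2^{O(\sqrt{\log d\log\log n})}}
\qquad\text{and hence}\qquad
f(K_n)\ge \frac{n}{2^{O(\sqrt{\log n\log\log n})}}. \]
These are the strongest earlier lower bounds for dense graphs of which we are aware. The same authors record the prevailing conjecture that $f(K_n)=\Omega(n)$. Typical orderings lend it some support: Lavrov and Loh~\cite{LL} proved that a uniformly random ordering of $E(K_n)$ has a monotone path of length $0.85n$ with probability tending to $1$, and Martinsson~\cite{Ma} improved the length to $n-1$.

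In this paper, we show that an $n$-vertex graph $G$ with average degree $d\ge2$ satisfies $f(G)=\Omega(d/(\log n\sqrt{\log d}))$ (Theorem~\ref{thm:dense}). We also show that the linear conjecture is false. For sufficiently large $n$, Corollaries~\ref{cor:lower} and~\ref{cor:upper} give
\[ \Bigl(\frac1{135}-o(1)\Bigr)\frac{n}{(\ln n)^{3/2}}\ \le\ f(K_n)\ \le\ \frac{12\,n\ln\ln n}{\ln n}. \]
The lower bound, proved in Sections~\ref{sec:dist}--\ref{sec:dense}, does not use height tables. It comes from maximizing a potential over probability distributions on monotone paths. The upper bound comes from a recursive random construction in Section~\ref{sec:upper}, which can be read independently.

\section{Path Distributions}\label{sec:dist}

Our starting point is Friedgut's pedestrian proof of the Graham--Kleitman bound for trails (see~\cite{W}). Put one walker on each vertex and process the edges in increasing order, each time exchanging the two walkers at the ends of the edge. Every edge adds $2$ to the total distance walked, so some walker goes far. To obtain paths, one can skip an edge whenever it would return a walker to a vertex already visited, as in~\cite{LL} and~\cite{DMPRT}. The difficulty is that nearly all edges might be skipped.

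We replace the walker at $v$ with a probability distribution on the monotone paths ending at $v$, and we replace the total distance with a potential that is comparable to it. The potential gives a small bonus when a vertex of a path ending at $v$ is already adjacent to $v$, so that an edge makes progress even when it cannot be used. The bonus stays bounded because two vertices are joined only once, a fact which also drives the token game of Milans~\cite{Mi}. Our way of using this fact was suggested by the forward--backward decomposition of Lyons and Zheng~\cite{LZ}, although we need no result from their paper.

Throughout Sections~\ref{sec:dist} and~\ref{sec:thr}, let $G$ be an edge-ordered graph with $n\ge3$ vertices and $m$ edges, and let $k$ be the maximum number of \emph{vertices} in a monotone path in $G$. For $0\le t\le m$, let $G_t$ be the spanning subgraph formed by the $t$ smallest edges. Set
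\[ \gamma=\frac1{1+\ln n},\qquad p=1-\gamma,\qquad \delta=\frac1{4\sqrt{1+\ln 4k}}, \]
and note that $\gamma<1/2$, that $\delta<1/4$, and that $n^{1/p-1}=(\e n)^\gamma=\e$. For a nonnegative vector $x$ indexed by $V(G)$, let $\|x\|=(\sum_v x_v^p)^{1/p}$. Since $0<p<1$, the reverse Minkowski inequality and the power mean inequality give
\begin{equation}\label{eq:norm}
\|x+y\|\ge\|x\|+\sum_v y_v \qquad\text{and}\qquad \|x\|\le \e\sum_v x_v
\end{equation}
for all nonnegative $x$ and $y$. We write $Q\preceq P$ when $Q$ is a nonempty initial segment of the path $P$, possibly $P$ itself.

\begin{definition}
A \emph{$t$-configuration} $\mu$ assigns to each vertex $v$ a probability distribution $\mu_v$ on the monotone paths in $G_t$ that end at $v$. For a monotone path $Q$ in $G$, let $\mu_v[Q]=\sum_{P\succeq Q}\mu_v(P)$. For $0\le s\le m$, the \emph{weight} $w_s(v,Q)$ is $\e^{\gamma\delta}$ if $v$ is adjacent in $G_s$ to the last vertex of $Q$, and is $1$ otherwise. The \emph{potential} $\Phi_s$ is given by
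\[ \Phi_s(\mu)=\sum_Q N_s(\mu,Q),\qquad\text{where}\qquad N_s(\mu,Q)=\bigl\|\bigl(w_s(v,Q)\,\mu_v[Q]\bigr)_{v\in V(G)}\bigr\| \]
and the sum is over all monotone paths $Q$ in $G$.
\end{definition}

If all monotone paths are short, then the potential is small.

\begin{lemma}\label{lem:small}
For every configuration $\mu$ and every $s$, we have $0\le\Phi_s(\mu)\le\e^{9/8}nk$.
\end{lemma}
\begin{proof}
A monotone path has at most $k$ nonempty initial segments, so $\sum_Q\mu_v[Q]\le k$ for each $v$. Each weight is at most $\e^{1/8}$, and the claim follows from the second inequality in~\eqref{eq:norm}.
\end{proof}

Let $t\ge1$, let $uv$ be the largest edge in $G_t$, and let $\mu$ be a $t$-configuration. The \emph{overlap} of $\mu$ is $\beta_u+\beta_v$, where $\beta_u$ is the probability that a path drawn from $\mu_u$ contains $v$, and $\beta_v$ is the probability that a path drawn from $\mu_v$ contains $u$. The overlap counts both the paths that have just used $uv$ and the paths that are prevented from using it.

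\begin{lemma}\label{lem:gain}
If a $t$-configuration $\mu$ has overlap $\beta$, then $\Phi_t(\mu)\ge\Phi_{t-1}(\mu)+\gamma\delta\beta$.
\end{lemma}
\begin{proof}
Let $uv$ be the largest edge in $G_t$. In passing from $w_{t-1}$ to $w_t$, the weight of $(u,Q)$ rises from $1$ to $\e^{\gamma\delta}$ for each $Q$ ending at $v$, and so does the weight of $(v,Q)$ for each $Q$ ending at $u$. No other weight changes. The sum of $\mu_u[Q]$ over all $Q$ ending at $v$ is $\beta_u$, and the sum of $\mu_v[Q]$ over all $Q$ ending at $u$ is $\beta_v$. By the first inequality in~\eqref{eq:norm}, the potential rises by at least $(\e^{\gamma\delta}-1)\beta$.
\end{proof}

For $t\ge1$, a $t$-configuration is \emph{optimal} if it maximizes $\Phi_{t-1}$ among all $t$-configurations. Note the shift in the index: the paths may use the newest edge, but the weights do not yet account for it. An optimal $t$-configuration exists by compactness. Given one, say $\mu$, we abbreviate $w_{t-1}(v,Q)$ to $w(v,Q)$ and $N_{t-1}(\mu,Q)$ to $N(Q)$. When $\mu_v[Q]>0$, the partial derivative of $N(Q)$ with respect to $\mu_v[Q]$ is
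\begin{equation}\label{eq:g}
g_v(Q)=w(v,Q)^p\left(\frac{N(Q)}{\mu_v[Q]}\right)^{\gamma},
\end{equation}
and $g_v(Q)\ge1$ since $N(Q)\ge\mu_v[Q]$. If $\mu_v[P]>0$, then $\mu_v[Q]>0$ for all $Q\preceq P$, and we define the \emph{value} of $P$ at $v$ to be $c_v(P)=\sum_{Q\preceq P}g_v(Q)$.

\begin{lemma}\label{lem:opt}
Let $\mu$ be an optimal $t$-configuration. There are numbers $\lambda_v\le 4k$, for $v\in V(G)$, with the following properties.
\begin{enumerate}
\item[(a)] If $\mu_v(P)>0$, then $c_v(P)=\lambda_v$.
\item[(b)] Let $u$ and $v$ be the ends of the largest edge in $G_t$, in either order. If $\mu_u(P)>0$ and $P$ does not contain $v$, then $\mu_v[P]>0$ and $c_v(P)<\lambda_v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P$ and $P'$ lie in the support of $\mu_v$. Moving mass $\eps$ from $P'$ to $P$ in $\mu_v$ changes $\Phi_{t-1}$ by $\eps(c_v(P)-c_v(P'))+o(\eps)$. Mass can be moved in either direction, so $c_v$ is constant on the support of $\mu_v$. Calling this constant $\lambda_v$ gives (a). We average (a) over $\mu_v$ and apply H\"older's inequality and Lemma~\ref{lem:small}. With sums taken over all $Q$ such that $\mu_v[Q]>0$, this yields
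\[ \lambda_v=\sum_Q\mu_v[Q]g_v(Q)=\sum_Q\bigl(w(v,Q)\mu_v[Q]\bigr)^pN(Q)^\gamma
\le(\e^{1/8}k)^p(\e^{9/8}nk)^\gamma=\e^{9/8}k\le4k. \]

Now let $P$ be as in (b). Since $P$ ends at $u$ and avoids $v$, and since $uv$ is the largest edge in $G_t$, appending $v$ produces a monotone path $Pv$ in $G_t$. If $\mu_v(Pv)>0$, then $\mu_v[P]>0$ and (a) gives $c_v(P)=\lambda_v-g_v(Pv)<\lambda_v$. Hence we may assume $\mu_v(Pv)=0$. No other path ending at $v$ extends $Pv$, so $\mu_v[Pv]=0$. Choose $P'$ in the support of $\mu_v$, and move mass $\eps$ from $P'$ to $Pv$. The only terms $N(Q)$ that can decrease are those with $Q\preceq P'$, and they decrease by $O(\eps)$.

If $\mu_v[P]=0$, then the term $N(P)$ becomes at least $(N(P)^p+\eps^p)^{1/p}$. Since $N(P)\ge\mu_u(P)>0$, this is an increase of $\Omega(\eps^p)$. As $p<1$, the potential increases when $\eps$ is small, contradicting optimality. Therefore $\mu_v[P]>0$. By~\eqref{eq:norm}, the term $N(Pv)$ increases by at least $\eps$, and so the potential changes by at least $\eps(c_v(P)+1-\lambda_v)+o(\eps)$. Optimality now gives $c_v(P)\le\lambda_v-1$.
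\end{proof}

\section{The Threshold Test}\label{sec:thr}

We now show that the overlap of an optimal configuration is at least an absolute constant. If the overlap were small, then by Lemma~\ref{lem:opt} we could usually tell whether a path was drawn from $\mu_u$ or from $\mu_v$ by comparing its values at $u$ and $v$. We follow this comparison as the path is revealed one vertex at a time. Were all weights equal, the verdict could only ever change toward the less likely of the two answers, and so it could not become reliable. The weights disturb this only when the likelihood ratio is close to the threshold used in the comparison, and we control the disturbance by averaging over the threshold. Averages of threshold tests are familiar from the theory of scoring rules~\cite{S}.

Fix an optimal $t$-configuration $\mu$ with overlap $\beta$, and let $uv$ be the largest edge in $G_t$. For $x\in\{u,v\}$ and a path $Q$ with $\mu_x[Q]>0$, the \emph{residual} of $Q$ at $x$ is $r_x(Q)=\lambda_x-c_x(Q)$. For the empty list, set $r_x(\varnothing)=\lambda_x$. Let $Q^-$ be the list obtained from $Q$ by deleting its last vertex. Since $Q$ extends to a path in the support of $\mu_x$, Lemma~\ref{lem:opt}(a) implies that
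\begin{equation}\label{eq:res}
r_x(Q)\ge0\qquad\text{and}\qquad r_x(Q^-)=r_x(Q)+g_x(Q)\ge1.
\end{equation}

Let $T$ be the set of paths $Q$ for which both $\mu_u[Q]$ and $\mu_v[Q]$ are positive. Note that $T$ is closed under taking nonempty initial segments. For $\theta\in[0,1]$ and $Q\in T\cup\{\varnothing\}$, let
\[ D_\theta(Q)=r_v(Q)-\e^{\gamma\theta}r_u(Q), \]
and define the \emph{verdict} $I_\theta(Q)$ to be $1$ if $D_\theta(Q)>0$ and $0$ otherwise. For $Q\in T$, let
\[ X_\theta(Q)=\bigl(\mu_u[Q]-\e^\theta\mu_v[Q]\bigr)\bigl(I_\theta(Q)-I_\theta(Q^-)\bigr). \]

\begin{lemma}\label{lem:test}
For each $\theta\in[0,1]$, we have $\sum_{Q\in T}X_\theta(Q)\ge1-\e\beta$.
\end{lemma}
\begin{proof}
For a monotone path $P$, let $P^*$ be its longest initial segment in $T\cup\{\varnothing\}$. We evaluate
\[ S=\sum_P\bigl(\mu_u(P)-\e^\theta\mu_v(P)\bigr)I_\theta(P^*) \]
in two ways. If $\mu_u(P)>0$ and $P$ avoids $v$, then Lemma~\ref{lem:opt} shows that $P\in T$ and $r_u(P)=0<r_v(P)$, so $I_\theta(P^*)=1$. If $\mu_v(P)>0$ and $P$ avoids $u$, then likewise $P\in T$ and $r_v(P)=0<r_u(P)$, so $I_\theta(P^*)=0$. Hence $S\ge1-\beta_u-\e^\theta\beta_v\ge1-\e\beta$.

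On the other hand, $I_\theta(P^*)-I_\theta(\varnothing)$ is the sum of $I_\theta(Q)-I_\theta(Q^-)$ over all $Q\in T$ with $Q\preceq P$. Exchanging the order of summation gives $S=(1-\e^\theta)I_\theta(\varnothing)+\sum_{Q\in T}X_\theta(Q)$, and the first term is not positive.
\end{proof}

The next lemma gains two factors of $\delta$. One arises because $X_\theta(Q)$ is small when it is positive, and the other because it is positive for few $\theta$.

\begin{lemma}\label{lem:avg}
For each $Q\in T$, we have $\displaystyle\int_0^1X_\theta(Q)\,d\theta\le8\delta^2\,\frac{\mu_u[Q]\,g_u(Q)}{r_u(Q^-)}$.
\end{lemma}
\begin{proof}
Define $\ell$ and $\zeta$ by $\e^\ell=\mu_u[Q]/\mu_v[Q]$ and $\e^{\gamma\zeta}=g_v(Q)/g_u(Q)$. By~\eqref{eq:g}, we have $\e^{\gamma\zeta}=(w(v,Q)/w(u,Q))^p\,\e^{\gamma\ell}$, and therefore $|\zeta-\ell|\le\delta$. Also,
\begin{align}
\mu_u[Q]-\e^\theta\mu_v[Q]&=\mu_u[Q]\,(1-\e^{\theta-\ell}),\label{eq:mass}\\
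D_\theta(Q)-D_\theta(Q^-)&=g_u(Q)\,(\e^{\gamma\theta}-\e^{\gamma\zeta}).\label{eq:step}
\end{align}

Suppose that $X_\theta(Q)>0$, so that the verdicts at $Q^-$ and $Q$ differ. If the verdict changes from $0$ to $1$, then both~\eqref{eq:mass} and~\eqref{eq:step} are positive, and so $\zeta<\theta<\ell$. If it changes from $1$ to $0$, then both are negative, and so $\ell<\theta<\zeta$. In either case, $\theta$ is within $\delta$ of both $\ell$ and $\zeta$. From~\eqref{eq:mass}, we obtain
\[ X_\theta(Q)\le(\e^\delta-1)\mu_u[Q]\le2\delta\mu_u[Q]. \]
Since the verdict changes, $0$ lies in the closed interval with ends $D_\theta(Q^-)$ and $D_\theta(Q)$. Using~\eqref{eq:step}, the mean value theorem, and $\gamma(1+\delta)<5/8<\ln2$, we obtain
\begin{equation}\label{eq:near}
|D_\theta(Q^-)|\le g_u(Q)\,|\e^{\gamma\theta}-\e^{\gamma\zeta}|\le \gamma\delta\,\e^{\gamma(1+\delta)}g_u(Q)\le2\gamma\delta\,g_u(Q).
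\end{equation}
The derivative of $D_\theta(Q^-)$ with respect to $\theta$ is at most $-\gamma\,r_u(Q^-)$ throughout $[0,1]$. Hence the values of $\theta$ with $|D_\theta(Q^-)|\le2\gamma\delta\,g_u(Q)$ lie in an interval of length at most $4\delta\,g_u(Q)/r_u(Q^-)$. By~\eqref{eq:near}, we have $X_\theta(Q)\le0$ outside this interval, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:log}
$\displaystyle\sum_{Q\in T}\frac{\mu_u[Q]\,g_u(Q)}{r_u(Q^-)}\le1+\ln4k$.
\end{lemma}
\begin{proof}
The sum is at most the expectation of $\sum_{Q\preceq P}g_u(Q)/r_u(Q^-)$ when $P$ is drawn from $\mu_u$. Fix $P$ in the support of $\mu_u$. Since $r_u(P)=0$, the term with $Q=P$ equals $1$. For every other term, \eqref{eq:res} gives $r_u(Q)\ge1$ and
\[ \frac{g_u(Q)}{r_u(Q^-)}=1-\frac{r_u(Q)}{r_u(Q^-)}\le\ln\frac{r_u(Q^-)}{r_u(Q)}. \]
These logarithms add up to $\ln(\lambda_u/r_u(P^-))$, which is at most $\ln4k$ because $\lambda_u\le4k$ and $r_u(P^-)\ge1$.
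\end{proof}

\begin{corollary}\label{cor:overlap}
Every optimal configuration has overlap at least $1/(2\e)$.
\end{corollary}
\begin{proof}
Integrate Lemma~\ref{lem:test} over $\theta\in[0,1]$. By Lemmas~\ref{lem:avg} and~\ref{lem:log} and the choice of $\delta$, we have $1-\e\beta\le8\delta^2(1+\ln4k)=1/2$.
\end{proof}

\section{Dense Graphs}\label{sec:dense}

\begin{theorem}\label{thm:dense}
If $G$ has $n\ge3$ vertices and average degree $d\ge1$, then
\[ f(G)\ge\frac{d}{135\,(1+\ln n)\sqrt{3+\ln d}}-1. \]
\end{theorem}
\begin{proof}
Fix an ordering of $E(G)$ whose longest monotone path has length $f(G)$, and use the notation of Section~\ref{sec:dist}, so that $k=f(G)+1$. Let $F_t$ be the maximum of $\Phi_t$ over all $t$-configurations. For $t\ge1$, let $\mu$ be an optimal $t$-configuration. Every $(t-1)$-configuration is also a $t$-configuration, so $\Phi_{t-1}(\mu)\ge F_{t-1}$. By Lemma~\ref{lem:gain} and Corollary~\ref{cor:overlap},
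\[ F_t\ge\Phi_t(\mu)\ge F_{t-1}+\frac{\gamma\delta}{2\e}. \]
Summing over $t$ and applying Lemma~\ref{lem:small} gives $m\gamma\delta/(2\e)\le F_m\le\e^{9/8}nk$. Since $16\e^{17/8}<135$, it follows that
\[ d=\frac{2m}{n}\le\frac{4\e^{17/8}k}{\gamma\delta}\le135\,k\,(1+\ln n)\sqrt{1+\ln4k}. \]
If $k>d$, then the theorem is immediate. Otherwise $1+\ln4k\le3+\ln d$, and we solve for $k$.
\end{proof}

Theorem~\ref{thm:dense} is stronger than R\"odl's bound once $d\ge C(\ln n)^2\ln\ln n$ for a suitable constant $C$. Taking $d=n-1$ gives our lower bound for complete graphs.

\begin{corollary}\label{cor:lower}
$f(K_n)\ge(\frac1{135}-o(1))\,n/(\ln n)^{3/2}$.
\end{corollary}

\section{Sublinear Orderings}\label{sec:upper}

Calderbank, Chung, and Sturtevant~\cite{CCS} label the vertices with binary vectors and order the edges according to the sums of their endpoints. The bipartite form of this ordering is built by repeatedly cutting both parts in half. We keep the recursion but choose every halving at random, independently of the others.

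Let $X$ and $Y$ be disjoint sets of size $M=2^h$. We define the \emph{halving coloring} of the complete bipartite graph with parts $X$ and $Y$, a random edge-coloring with colors $0,\ldots,M-1$. If $h=0$, then the single edge has color $0$. Otherwise, choose independent uniformly random partitions $X=X_0\cup X_1$ and $Y=Y_0\cup Y_1$ into equal halves. The four subgraphs induced by the sets $X_i\cup Y_j$ are \emph{blocks}; a block is \emph{low} if $i=j$ and \emph{high} if $i\ne j$. Give the four blocks independent halving colorings, and then add $M/2$ to each color in the high blocks. By induction, each color class is a perfect matching. The distribution of the coloring is invariant under permutations of $X$ and permutations of $Y$.

For a vertex $x$ and a set of colors $A$, let $W(x,A)$ be the walk that starts at $x$ and follows one edge of each color in $A$, taking the colors in increasing order. A \emph{dyadic interval} is a set of colors of the form $\{i2^j,\ldots,(i+1)2^j-1\}$. Let
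\[ \Gamma_h(A)=\sum_J\frac{|A\cap J_0|\,|A\cap J_1|-|A\cap J|}{2|J|}, \]
where $J$ runs over the dyadic intervals of size at least $2$, and $J_0$ and $J_1$ are the lower and upper halves of $J$.

\begin{lemma}\label{lem:prob}
For each vertex $x$ and each set of colors $A$, the probability that $W(x,A)$ is a path is at most $\exp(-\Gamma_h(A))$.
\end{lemma}
\begin{proof}
We use induction on $h$. For $h=0$, the bound equals $1$. For $h\ge1$, write $A=A_0\cup(A_1+M/2)$ with $A_0,A_1\subseteq\{0,\ldots,M/2-1\}$, and let $a_i=|A_i|$. We have
\begin{equation}\label{eq:rec}
\Gamma_h(A)=\Gamma_{h-1}(A_0)+\Gamma_{h-1}(A_1)+\frac{a_0a_1-a_0-a_1}{2M}.
\end{equation}
Condition on the partitions of $X$ and $Y$. The first $a_0$ steps of $W(x,A)$ form a walk $W_0$ in the low block $B_0$ containing $x$, and $W_0$ is a path with probability at most $\exp(-\Gamma_{h-1}(A_0))$. Condition further on a coloring of $B_0$ for which $W_0$ is a path, and let $z$ be the last vertex of $W_0$. The remaining $a_1$ steps form a walk $W_1$ from $z$ in the high block $B_1$ containing $z$. Since $B_1$ is colored independently of $B_0$, the walk $W_1$ is a path with probability at most $\exp(-\Gamma_{h-1}(A_1))$.

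Let $Z$ be the member of $\{X_0,X_1,Y_0,Y_1\}$ containing $z$; it is a part of both $B_0$ and $B_1$. When $W_i$ is a path, it has exactly $s_i=\floor{a_i/2}$ vertices in $Z-z$. The distribution of the coloring of $B_1$ is invariant under permutations of $Z-z$. Consequently, given that $W_1$ is a path, its vertices in $Z-z$ form a uniformly random subset of size $s_1$. Since $|Z-z|<M/2$, this subset avoids $W_0$ with probability at most
\[ \left(1-\frac{2s_0}{M}\right)^{s_1}\le\exp\left(-\frac{2s_0s_1}{M}\right)\le\exp\left(-\frac{a_0a_1-a_0-a_1}{2M}\right). \]
The last step uses $4s_0s_1\ge a_0a_1-a_0-a_1$, which is trivial if $a_0a_1=0$ and follows from $2s_i\ge a_i-1$ otherwise. All three events are needed for $W(x,A)$ to be a path. Multiplying the three bounds and using~\eqref{eq:rec} completes the induction.
\end{proof}

However the colors in $A$ are placed, the $h$ levels of the recursion together make $\Gamma_h(A)$ large.

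\begin{lemma}\label{lem:gamma}
If $|A|=a$, then $\Gamma_h(A)\ge\dfrac{ha^2}{8M}-a$.
\end{lemma}
\begin{proof}
For $0\le j\le h$, let $S_j$ be the sum of $|A\cap J|^2$ over the $M/2^j$ dyadic intervals $J$ of size $2^j$. We have $S_0=a$, and $S_j\ge2^ja^2/M$ by the Cauchy--Schwarz inequality. For $j\ge1$, the sum of $|A\cap J_0|\,|A\cap J_1|$ over the same intervals is $(S_j-S_{j-1})/2$. Therefore
\[ \Gamma_h(A)=\sum_{j=1}^h\left(\frac{S_j-S_{j-1}}{2^{j+2}}-\frac{a}{2^{j+1}}\right)
\ge\sum_{j=1}^h\frac{S_j}{2^{j+3}}-\frac{S_0}8-\frac a2\ge\frac{ha^2}{8M}-a. \qedhere \]
\end{proof}

\begin{theorem}\label{thm:bip}
If $M=2^h$ with $h\ge7$, then $f(K_{M,M})<8M(\ln h)/h$.
\end{theorem}
\begin{proof}
Take a halving coloring of $K_{M,M}$ and order the edges by color, breaking ties arbitrarily. Let $a=\ceil{8M(\ln h)/h}$, and note that $a>h+1$. Incident edges have distinct colors, so each monotone path of length $a$ equals $W(x,A)$ for some vertex $x$ and some set $A$ of $a$ colors. By Lemmas~\ref{lem:prob} and~\ref{lem:gamma}, the expected number of such paths is at most
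\[ 2M\binom Ma\exp\left(a-\frac{ha^2}{8M}\right)
\le2M\left(\frac{\e^2M}{a}\,\e^{-ha/(8M)}\right)^a
\le2M\left(\frac{\e^2}{8\ln h}\right)^a\le2^{h+1-a}<1. \]
Hence some ordering has no monotone path of length $a$, and so $f(K_{M,M})\le a-1$.
\end{proof}

\begin{corollary}\label{cor:upper}
If $n$ is sufficiently large, then $f(K_n)\le12\,n\ln\ln n/\ln n$.
\end{corollary}
\begin{proof}
Let $M=2^h$ be the power of $2$ with $n\le M<2n$. Label the vertices of $K_M$ with the binary strings of length $h$, and group the edges by the first position in which their endpoints differ. This decomposes $K_M$ into graphs $H_0,\ldots,H_{h-1}$, where each component of $H_j$ is a copy of $K_{2^j,2^j}$. Order each component optimally, and let each $E(H_j)$ be an interval in the ordering of $E(K_M)$. The edges of a monotone path that belong to $H_j$ then form a monotone path in one component of $H_j$. Restricting the ordering to $K_n$ gives
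\[ f(K_n)\le\sum_{j=0}^{h-1}f(K_{2^j,2^j}). \]
Since $f(K_{2^j,2^j})<2^{j+1}$, the terms with $j<h-\sqrt h$ contribute $O(M2^{-\sqrt h})$. By Theorem~\ref{thm:bip}, each remaining term is at most $(8+o(1))2^j(\ln h)/h$. The sum is therefore at most $(8+o(1))M(\ln h)/h$, which is at most $(16\ln2+o(1))\,n\ln\ln n/\ln n$. Finally, $16\ln2<12$.
\end{proof}

We have not determined the exact order of $f(K_n)$: Corollaries~\ref{cor:lower} and~\ref{cor:upper} differ by a factor of order $\sqrt{\log n}\,\log\log n$. We expect the upper bound to be nearer the truth, and we conjecture that $f(K_n)=n/(\log n)^{1+o(1)}$. It would also be interesting to decide whether the factor $1+\ln n$ in Theorem~\ref{thm:dense} can be replaced by a power of $\log d$.

\end{document}
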